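# Stability of matter in the self-generated magnetic field up to the critical coupling

Claude

*Autonomous unpublished manuscript*

## 1 Problem

We study $N$ electrons with the Pauli kinetic energy, $M$ static nuclei, and a classical magnetic field whose energy is included in the Hamiltonian:

$$
\mathsf H=\sum_{n}\mathcal D_{A,n}^2-\sum_{n,j}\frac{Z_j}{|x_n-\mathsf x_j|}+\sum_{n<n'}\frac1{|x_n-x_{n'}|}+\sum_{j<k}\frac{Z_jZ_k}{|\mathsf x_j-\mathsf x_k|}+\frac1{8\pi\alpha^2}\int|\nabla\times A|^2dx. \tag{1.1}
$$

Here $\mathcal D_A=(D-A)\cdot\boldsymbol\sigma$ acts in $L^2(\mathbb R^3,\mathbb C^2)$ and $D=-i\nabla$. All vector potentials are real, with $A\in L^6$ and $\partial A=(\partial_iA_j)\in L^2$.

Let $\mathsf E(N,M,Z,\alpha)$ be the infimum of $\langle\Psi,\mathsf H\Psi\rangle$ over normalized antisymmetric $\Psi\in H^1$, over $A$, over distinct positions $\mathsf x_j$, and over charges $0\le Z_j\le Z$. Define two thresholds:

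- $Z_{\rm at}(\alpha)$ is the supremum of those $Z$ for which $\mathsf E(N,1,Z,\alpha)>-\infty$ for all $N$ (stability of atoms);
- $Z_{\rm mat}(\alpha)$ is the supremum of those $Z$ for which $\mathsf E(N,M,Z,\alpha)\ge -C(Z,\alpha)(N+M)$ for all $N,M$ (stability of matter).

Clearly $Z_{\rm mat}\le Z_{\rm at}$. The relevant coupling is

$$\kappa=8\pi Z\alpha^2. \tag{1.2}$$

Since $\mathcal D_A$ may have zero modes, an atom collapses if $\kappa$ is large [FLL, LoY]. Atoms are stable if $\kappa$ is small, while matter is unstable for large $\alpha$ regardless of $Z$ [LL]. Fefferman [F] and Lieb, Loss and Solovej [LLS] proved stability of matter when both parameters are small; the conditions in [LLS] are $Z\alpha^2\le0.041$ and $\alpha\le0.06$. The later approach of [LSS] and the non-Abelian extension [RSS] also impose smallness conditions that come from Lieb–Thirring constants.

These results leave open where matter actually loses stability. In particular, can many nuclei together destroy it at a coupling which a single atom still tolerates? For pseudo-relativistic matter with small $\alpha$ the answer is negative, by Lieb and Yau [LiY] and, with a magnetic field, by Frank, Lieb and Seiringer [FLS]. To our knowledge no such result was available for (1.1).

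Let $\kappa_c$ be the largest constant such that

$$
\kappa_c\sum_{k}\int\frac{|u_k|^2}{|x|}\,dx\le\int|\nabla\times A|^2dx \tag{1.3}
$$

for every $A$ and every finite orthonormal family $u_k\in\ker\mathcal D_A$. We prove (Theorem 4.3 and Corollary 4.4) that

$$
\lim_{\alpha\to0}8\pi\alpha^2Z_{\rm mat}(\alpha)=\lim_{\alpha\to0}8\pi\alpha^2Z_{\rm at}(\alpha)=\kappa_c. \tag{1.4}
$$

For every $\kappa<\kappa_c$ we also show that the energy per nucleus has the Thomas–Fermi asymptotics, uniformly in $M$. For small $\kappa$ we obtain the Scott correction, again uniformly in $M$ (Theorem 4.5). With a self-generated field, such asymptotics were proved for small $\kappa$ and fixed $M$ in [ES, EFS2]. Without a field, the leading term uniformly in $M$ goes back to [T].

The method develops Ivrii's decoupling of singularities [I, Section 5], where $M$ is fixed and $\kappa$ is small. Each nucleus is reduced by scaling to an exactly Coulomb problem and receives almost all of the field energy around it. The zone between the nuclei receives only a small fraction. When the field has to be cut off, this is done in a dyadic shell carrying little energy. We add a local one-centre inequality valid for all $\kappa<\kappa_c$, and we charge the decoupling errors to the repulsion between nearest neighbours. This removes the dependence on $M$.

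## 2 Preliminary analysis

### 2.1 Rough estimates

Constants $C,c,c_0,c_1$ are absolute, $\|\cdot\|$ is the $L^2$ norm, and $\operatorname{Tr}^-$ is the sum of the negative eigenvalues. We have $\|\nabla\times A\|\le\|\partial A\|$, with equality in the gauge $\nabla\cdot A=0$. Since $A\in L^6$, the operator $\mathcal D_A$ is self-adjoint on $H^1$, with core $C_0^\infty$.

A *density matrix* is an operator $\gamma=\sum_k|u_k\rangle\langle u_k|\le1$ with $\sum_k\|u_k\|_{H^1}^2<\infty$. We write

$$\rho_\gamma=\sum_k|u_k|^2,\qquad T_A(\gamma)=\sum_k\|\mathcal D_Au_k\|^2,$$

and say that $\gamma$ is supported in a set if $\rho_\gamma$ vanishes outside it. For a real partition of unity $\sum\chi_j^2=1$, discrete or continuous,

$$
\sum_jT_A(\chi_j\gamma\chi_j)=T_A(\gamma)+\int\sum_j|\nabla\chi_j|^2\rho_\gamma\,dx. \tag{2.1}
$$

Suppose $\gamma$ is supported in a ball $\mathcal B$. We may remove the mean of $A$ over $\mathcal B$ by a gauge transformation and then replace $A$ by a compactly supported extension of $A|_{\mathcal B}$. By the Poincaré inequality and scaling, this can be done so that

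$$
\|\partial A\|^2\le C\int_{\mathcal B}|\partial A|^2dx. \tag{2.2}
$$

We use the magnetic Lieb–Thirring inequality of [LLS] (see [EFS1, Theorem 3.1]). For $W\ge0$ and $t>0$ it reads

$$
\int W\rho_\gamma\,dx\le tT_A(\gamma)+Ct^{-3/2}\int W^{5/2}dx+C\|\partial A\|^{3/2}\|W\|_4. \tag{2.3}
$$

For any $\varepsilon>0$ the last term does not exceed $\varepsilon\|\partial A\|^2+C\varepsilon^{-3}\int W^4dx$.

**Proposition 2.1.** *For all $t>0$*

$$
\int\rho_\gamma^{4/3}dx\le C\bigl(tT_A(\gamma)+t^{-1}\operatorname{Tr}\gamma+\|\partial A\|^2\bigr). \tag{2.4}
$$

*Proof.* Let $W=c\rho_\gamma^{1/3}$ where this exceeds $t^{-1}$, and $W=0$ elsewhere. Then $t^{-3/2}W^{5/2}\le W^4\le c^4\rho_\gamma^{4/3}$, and (2.3) gives

$$c\int\rho_\gamma^{4/3}\le t^{-1}\operatorname{Tr}\gamma+tT_A(\gamma)+\|\partial A\|^2+Cc^4\int\rho_\gamma^{4/3}.$$

The integral is finite because $\rho_\gamma\in L^1\cap L^3$. Take $c$ small. ∎

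### 2.2 Zero modes

**Proposition 2.2.** $\ \frac32\sqrt3\,\pi\le\kappa_c\le9\pi^3$.

*Proof.* The normalized zero mode of [LoY] has $|u|^2=\pi^{-2}(1+|x|^2)^{-2}$ and $|\nabla\times A|=12(1+|x|^2)^{-2}$. The two integrals in (1.3) equal $2/\pi$ and $18\pi^2$, which gives the upper bound.

The lower bound is a variant of the square-root argument of [LSS]. For Hermitian matrix potentials $W$, the negative eigenvalues $\lambda_k$ of $(D-A)^2-W$ satisfy

$$
\sum_k|\lambda_k|^{1/2}\le\frac1{8\pi}\int\operatorname{tr}W_+^2\,dx. \tag{2.5}
$$

The constant is four times the semiclassical one. It comes from the one-dimensional operator-valued bounds of [HLW, LW], applied to each coordinate in turn after gauging away the corresponding component of $A$.

Let $u_k$ be orthonormal zero modes. We may assume that they diagonalize the form $\|(D-A)u\|^2$ on their span, with values $e_k$. Recall that $\mathcal D_A^2=(D-A)^2-\boldsymbol\sigma\cdot(\nabla\times A)$. Hence on this span the form of $\frac34(D-A)^2-\boldsymbol\sigma\cdot(\nabla\times A)$ has eigenvalues $-e_k/4$. By the min–max principle and (2.5),

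$$\tfrac12\sum_ke_k^{1/2}\le\bigl(\tfrac34\bigr)^{-3/2}\tfrac1{8\pi}\|\nabla\times A\|^2 .$$

Finally, $\int|u_k|^2|x|^{-1}dx\le\|\nabla|u_k|\|\le e_k^{1/2}$ by the hydrogen and diamagnetic inequalities. ∎

### 2.3 Weyl estimates

Put $c_{\rm W}=2/(15\pi^2)$. For a bounded function $W\ge0$ and $s>0$, let $W^+(y)$ and $W^-(y)$ be the supremum and the infimum of $W$ on $B(y,s)$.

**Proposition 2.3.** (i) *For $\varepsilon\in(0,1)$ and all $A,\gamma$,*

$$
\int W\rho_\gamma\le T_A(\gamma)+(1+\varepsilon)c_{\rm W}\int(W^+)^{5/2}+C_\varepsilon\|W\|_\infty^{1/2}\|\partial A\|^2+C_\varepsilon s^{-2}\operatorname{Tr}\gamma. \tag{2.6}
$$

(ii) *If also $W\in L^{3/2}$, then for every $A$ there is a density matrix $\gamma'$ supported in $\{W>0\}$ such that*

$$
\int W\rho_{\gamma'}-T_A(\gamma')\ge c_{\rm W}\int(W^-)^{5/2}-Cs^{-2}\int W^{3/2}-Cs^2\|W\|_\infty^{3/2}\|\partial A\|^2. \tag{2.7}
$$

*Proof.* (i) Theorem 2.2 of [EFS1] states that for $V\in L^{5/2}\cap L^4$

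$$\hbar^3\inf_{A\in H^1}\Bigl(\operatorname{Tr}^-\bigl(((\hbar D-A)\cdot\boldsymbol\sigma)^2-V\bigr)+\nu\|\nabla\times A\|^2\Bigr)\to-c_{\rm W}\int V_+^{5/2}$$

as $\hbar\to0$ and $\nu\hbar\to\infty$. Apply it to the indicator of the unit ball, with $\nu\hbar$ a large constant and $\hbar=s^{-1}w^{-1/2}$. After rescaling and using (2.2), we find $L=L(\varepsilon)$ such that

$$w\operatorname{Tr}\gamma\le T_A(\gamma)+(1+\tfrac\varepsilon3)c_{\rm W}w^{5/2}|\mathcal B|+Lw^{1/2}\int_{\mathcal B}|\partial A|^2+Ls^{-2}\operatorname{Tr}\gamma$$

whenever $\gamma$ is supported in a ball $\mathcal B$ of radius $s$ and $w\ge Ls^{-2}$. Because of the last term, this also holds for $0\le w<Ls^{-2}$.

Choose $g\in C_0^\infty(B(0,s))$ with $0\le g\le1$, $|\nabla g|\le C_\varepsilon s^{-1}$ and $(1+\frac\varepsilon3)\|g\|^2\ge|B(0,s)|$. Put $g_y=g(\cdot-y)$ and apply the last inequality to $g_y\gamma g_y$ with $w=W^+(y)$. Integrating with respect to $\|g\|^{-2}dy$ and using (2.1), we get (2.6).

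(ii) We use coherent states in a local gauge. Now let $g=s^{-3/2}g_1(\cdot/s)$, with a fixed real normalized $g_1\in C_0^\infty(B(0,1))$. Put

$$A_y=\int g_y^2A\,dx,\qquad f_{y,p}=g_ye^{i(p+A_y)\cdot x},\qquad \gamma'=\iint_{|p|^2<W^-(y)}|f_{y,p}\rangle\langle f_{y,p}|\otimes1_{\mathbb C^2}\,\frac{dy\,dp}{(2\pi)^3}.$$

Then $0\le\gamma'\le1$, and $\gamma'$ has the required support. Summed over the two spin states, the kinetic energy of $f_{y,p}$ is

$$2\|(D-A)f_{y,p}\|^2=2\Bigl(|p|^2+\|\nabla g\|^2+\int g_y^2|A-A_y|^2dx\Bigr).$$

Moreover $\int W|f_{y,p}|^2\ge W^-(y)$, and the Poincaré inequality gives $\iint g_y^2|A-A_y|^2dx\,dy\le Cs^2\|\partial A\|^2$. Integration in $p$ and $y$ yields (2.7). ∎

## 3 Single singularity

### 3.1 Coulomb potential

The next inequality has the sharp coupling and involves the field only in the ball where the electrons are. For one electron in the whole space, the passage from collapse to a zero mode is due to [FLL].

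**Theorem 3.1.** *Let $0<\kappa'<\kappa_c$ and $t>0$. There is $C(\kappa',t)$ such that for all $r>0$, all $A$ and all $\gamma$ supported in $B(0,r)$*

$$
\int\frac{\rho_\gamma}{|x|}\,dx\le t\,r\,T_A(\gamma)+\frac1{\kappa'}\int_{B(0,r)}|\partial A|^2dx+\frac{C(\kappa',t)}r. \tag{3.1}
$$

*Proof.* (i) *Rescaling.* By scaling it suffices to take $r=1$. Suppose that for every $n$ the inequality fails with the constant $n/\kappa'$ for some $A_n,\gamma_n$. We may assume (2.2). Put

$$\lambda_n=n+\int_{B(0,1)}|\partial A_n|^2dx.$$

Dilate $\gamma_n$ unitarily by the factor $\lambda_n$, and replace $A_n$ by $\lambda_n^{-1}A_n(\cdot/\lambda_n)$. Keep the same names, and write $\rho_n=\rho_{\gamma_n}$ and $T_n=T_{A_n}(\gamma_n)$. Then $\gamma_n$ is supported in $B(0,\lambda_n)$, and

$$
\int_{B(0,\lambda_n)}|\partial A_n|^2\le1,\qquad\|\partial A_n\|\le C,\qquad\int\frac{\rho_n}{|x|}\ge\frac1{\kappa'}+t\lambda_nT_n. \tag{3.2}
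$$

(ii) *The exterior zone.* Fix $R\ge1$. Apply (2.3) to $W=|x|^{-1}1_{\{R<|x|<\lambda_n\}}$, with $t\lambda_n/2$ in place of $t$. Since $\int W^{5/2}\le C\lambda_n^{1/2}$ and $\|W\|_4\le CR^{-1/4}$, we obtain from (3.2)

$$
\int_{|x|<R}\frac{\rho_n}{|x|}\ge\frac1{\kappa'}+\frac t2\lambda_nT_n-CR^{-1/4}-Ct^{-3/2}\lambda_n^{-1}. \tag{3.3}
$$

(iii) *The interior zone.* The potentials $A_n$ are bounded in $L^6$. For $u\in H^1$ we have

$$\|\nabla u\|\le\|\mathcal D_{A_n}u\|+\|A_n\|_6\|u\|_3,\qquad \|u\|_3\le C\|u\|^{1/2}\|\nabla u\|^{1/2},$$

and therefore $\|\nabla u\|\le2\|\mathcal D_{A_n}u\|+C\|u\|$. Also, (2.3) with $W=1_{B(0,2R)}$ gives $\int_{B(0,2R)}\rho_n\le T_n+C_R$.

Take $\zeta\in C_0^\infty(B(0,2R))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B(0,R)$. Put

$$G_n=(1-\Delta)^{1/2}\zeta\gamma_n\zeta(1-\Delta)^{1/2},\qquad K=(1-\Delta)^{-1/2}|x|^{-1}(1-\Delta)^{-1/2}.$$

The operator $K$ is compact, and the preceding bounds show that

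$$
\operatorname{Tr}G_n\le C_R(T_n+1),\qquad\int_{|x|<R}\frac{\rho_n}{|x|}\le\operatorname{Tr}KG_n. \tag{3.4}
$$

For $R=1$, (3.3) and (3.4) give $\frac t2\lambda_nT_n\le C(T_n+1)$ for large $n$. Hence $T_n\to0$.

(iv) *The limit.* Pass to a subsequence such that $\partial A_n\rightharpoonup\partial A$ in $L^2$, $A_n\to A$ in $L^2_{\rm loc}$ with $A\in L^6$, and $\gamma_n\to\gamma$ in the weak operator topology. Then $0\le\gamma\le1$. The first bound in (3.2), used on each fixed ball, gives $\|\partial A\|\le1$.

For $f\in C_0^\infty$ we have $\mathcal D_{A_n}f\to\mathcal D_Af$ in $L^2$, and

$$\langle\mathcal D_{A_n}f,\gamma_n\mathcal D_{A_n}f\rangle\le T_n\|f\|^2\to0 .$$

Thus $\gamma\mathcal D_Af=0$. So the range of $\gamma$ lies in $\ker\mathcal D_A$, and $\gamma$ is bounded by the projector onto this kernel. By (1.3), the density $\rho$ of $\gamma$ satisfies $\int\rho|x|^{-1}\le\kappa_c^{-1}$.

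For fixed $R$ the operators $G_n$ are bounded in trace norm. They therefore converge weak-$*$ to $(1-\Delta)^{1/2}\zeta\gamma\zeta(1-\Delta)^{1/2}$. Since $K$ is compact,

$$\operatorname{Tr}KG_n\to\int\zeta^2\rho\,|x|^{-1}dx\le\kappa_c^{-1}.$$

Now (3.3) and (3.4) give $\kappa_c^{-1}\ge\kappa'^{-1}-CR^{-1/4}$. For large $R$ this contradicts $\kappa'<\kappa_c$. ∎

**Proposition 3.2.** *Let $\bar\kappa>\kappa_c$. There are $N$ and $Z_0$ such that $\mathsf E(N,1,Z,\alpha)=-\infty$ whenever $Z\ge Z_0$ and $8\pi Z\alpha^2\ge\bar\kappa$.*

*Proof.* Choose $A$ and orthonormal zero modes $u_1,\dots,u_N$ with

$$\delta:=\sum_k\int|u_k|^2|x|^{-1}dx-\bar\kappa^{-1}\|\nabla\times A\|^2>0.$$

Their Slater determinant has zero kinetic energy and a finite electron repulsion $I$, which does not depend on $Z$. Its total energy is at most $I-Z\delta$, which is negative for large $Z$. Contracting the state and the field by a factor $\lambda$ multiplies this energy by $\lambda$. Let $\lambda\to\infty$. ∎

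### 3.2 Thomas–Fermi potential

Let $\phi=|x|^{-1}-\rho^{\rm TF}*|x|^{-1}$, with $\rho^{\rm TF}=\frac52c_{\rm W}\phi^{3/2}$, be the Thomas–Fermi potential of the neutral atom of unit charge. We recall from [LS] that $\phi$ is radial, that $r\phi(r)$ decreases from $1$ to $0$, and that $\phi(r)\asymp\min(r^{-1},r^{-4})$. The Thomas–Fermi energy is

$$
e_{\rm TF}=-c_{\rm W}\int\phi^{5/2}dx-d_{\rm TF}<0,\qquad d_{\rm TF}=\frac1{8\pi}\bigl\|\nabla(|x|^{-1}-\phi)\bigr\|^2. \tag{3.5}
$$

For small $h>0$ put

$$\Phi(x)=h^2\phi(h^2x),\qquad\mathsf{Weyl}(b)=c_{\rm W}\int_{|x|>b}\Phi^{5/2}dx,\qquad Y(b)=h^{-1}(h^2b)^{-7}.$$

Then $\Phi\le|x|^{-1}$ and $\Phi\le Ch^{-6}|x|^{-4}$. The two-sided bound on $\phi$ gives, for $0\le\eta\le\frac12$,

$$
\mathsf{Weyl}(0)\asymp h^{-1},\qquad\mathsf{Weyl}(b)\le CY(b),\qquad\mathsf{Weyl}((1-\eta)b)\le(1+C\eta)\mathsf{Weyl}(b). \tag{3.6}
$$

The rest of this subsection is needed only for Theorem 4.5. By [EFS2] there are $\kappa_0>0$ and a continuous non-increasing function $S$ on $(0,\kappa_0]$, with $S(0+)=\frac18$, such that the following two asymptotics hold for fixed $\kappa\le\kappa_0$. First, as $\hbar\to0$,

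$$
\inf_A\Bigl(\operatorname{Tr}^-\bigl(((\hbar D-A)\cdot\boldsymbol\sigma)^2-\phi\bigr)+\frac{\|\partial A\|^2}{\kappa\hbar^2}\Bigr)=-\frac{c_{\rm W}}{\hbar^3}\int\phi^{5/2}+\frac{2S(\kappa)+o(1)}{\hbar^2}. \tag{3.7}
$$

(Theorem 4.3 of [I] improves this remainder to $O(\hbar^{-4/3})$.) Second, as $Z\to\infty$ with $8\pi Z\alpha^2=\kappa$, the energy of the neutral atom is

$$
e_{\rm TF}Z^{7/3}+2S(\kappa)Z^2+o(Z^2). \tag{3.8}
$$

We may assume $\kappa_0<\kappa_c$.

**Proposition 3.3.** *Fix $\kappa'\in(0,\kappa_0]$ and $\varepsilon,\theta,q>0$. If $h$ is small enough, then for all $\beta\ge\theta h^{-2}$, all $A$ and all $\gamma$ supported in $B(0,\beta)$*

$$
\begin{aligned}
\int\Phi\rho_\gamma\le{}&(1-qh^2)T_A(\gamma)+(\kappa'^{-1}+\varepsilon)\|\partial A\|^2\\
&+\mathsf{Weyl}(0)-\mathsf{Weyl}(\beta)-2S(\kappa')+\varepsilon\bigl(1+Y(\beta)\bigr).
\end{aligned} \tag{3.9}
$$

*Proof.* Take $\hbar^2=(1-qh^2)h^2$ in (3.7), replace $A$ by $\hbar A$, dilate by $h^{-2}$ and multiply by $h^2$. For every $A$ and every density matrix $\tilde\gamma$ this gives

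$$
\int\Phi\rho_{\tilde\gamma}\le(1-qh^2)T_A(\tilde\gamma)+\kappa'^{-1}\|\partial A\|^2+\mathsf{Weyl}(0)-2S(\kappa')+o(1). \tag{3.10}
$$

Let $\gamma'$ be given by Proposition 2.3(ii) with $W=\Phi1_{\{|x|>\beta\}}$ and $s=h^{-7/5}$. By (3.6) and the bounds on $\Phi$, the three terms in (2.7) satisfy

$$c_{\rm W}\int(W^-)^{5/2}\ge(1-Cs/\beta)\mathsf{Weyl}(\beta)\ge\mathsf{Weyl}(\beta)-C_\theta h^{3/5}Y(\beta),$$

$$s^{-2}\int W^{3/2}\le Ch^{-1/5}(h^2\beta)^{-3}=Ch^{8/35}Y(\beta)^{3/7},\qquad s^2\|W\|_\infty^{3/2}\le C_\theta h^{1/5}.$$

The supports of $\gamma$ and $\gamma'$ are disjoint, so $\tilde\gamma=\gamma+\gamma'$ is a density matrix. Insert it in (3.10) and subtract (2.7). ∎

## 4 Several singularities

### 4.1 Scaling and electrostatics

The expectation of $\mathsf H$ is affine in each $Z_j$. For lower bounds it is therefore enough to consider $Z_j\in\{0,Z\}$, as observed in [DL]. The coefficient of $M$ in our final bounds is negative, so we may discard the nuclei of zero charge. From now on all $Z_j=Z$ and $\nabla\cdot A=0$.

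Put $h=Z^{-1/3}$, and measure lengths in units of $Z^{-1}$ and energies in units of $Z^2$. Then

$$
Z^{-2}\mathsf H=\sum_n\bigl(\mathcal D_{A,n}^2-U(x_n)\bigr)+h^3\sum_{n<n'}|x_n-x_{n'}|^{-1}+h^{-3}\mathsf U+\kappa^{-1}\|\partial A\|^2, \tag{4.1}
$$

where $U=\sum_j|x-\mathsf x_j|^{-1}$ and $\mathsf U=\sum_{j<k}|\mathsf x_j-\mathsf x_k|^{-1}$.

Let $\Gamma_j$ be the Voronoi cell of $\mathsf x_j$. Let $a_j$ be half the distance from $\mathsf x_j$ to the nearest other nucleus, with $a_1=\infty$ if $M=1$. The balls $B(\mathsf x_j,a_j)\subset\Gamma_j$ are disjoint. Define

$$
V(x)=\Phi(x-\mathsf x_j)\ \text{ in }\Gamma_j,\qquad F_j=\int_{B(\mathsf x_j,a_j)}|\partial A|^2dx,\qquad X_j=\begin{cases}h^{-3}a_j^{-1},&a_j<h^{-2},\\ Y(a_j),&a_j\ge h^{-2}.\end{cases} \tag{4.2}
$$

Note that $\sum_jF_j\le\|\partial A\|^2$. The next reduction uses the nearest-nucleus test potential of [LiY], with the screened potential $\Phi$ in place of $|x|^{-1}$.

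**Proposition 4.1.** *Let $\gamma$ be the one-particle density matrix of $\Psi$. Then*

$$
\begin{aligned}
Z^{-2}\langle\Psi,\mathsf H\Psi\rangle\ge{}&(1-c_1h^2)T_A(\gamma)-\int V\rho_\gamma+(\kappa^{-1}-c_1h^3)\|\partial A\|^2\\
&-Mh^{-1}d_{\rm TF}+c_0\sum_jX_j-c_1h^4N.
\end{aligned} \tag{4.3}
$$

*Proof.* Write $\rho=\rho_\gamma$ and $\mathsf D(\rho)=\frac12\iint\rho(x)\rho(y)|x-y|^{-1}dx\,dy$. By the Lieb–Oxford inequality [LO], the expectation of $\sum|x_n-x_{n'}|^{-1}$ is at least $\mathsf D(\rho)-1.68\int\rho^{4/3}$. Proposition 2.1 with $t=h^{-1}$ then accounts for the three terms containing $c_1$.

Put $\psi=U-V$ and $\psi_0=|x|^{-1}-\Phi$. The function $\psi$ is continuous and vanishes at infinity. Its gradient is $O(|x-\mathsf x_j|^{-1/2})$ near $\mathsf x_j$, locally bounded elsewhere, and $O(|x|^{-2})$ at infinity. By the Cauchy–Schwarz inequality,

$$
h^3\mathsf D(\rho)\ge\int\psi\rho-\frac{h^{-3}}{8\pi}\|\nabla\psi\|^2. \tag{4.4}
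$$

To compute $\|\nabla\psi\|^2$, let $\Omega_r$ be the complement of $\bigcup_jB(\mathsf x_j,r)$. We have

$$|\nabla\psi|^2=|\nabla V|^2-|\nabla U|^2+2\nabla U\cdot\nabla\psi.$$

As $r\to0$,

$$\frac1{8\pi}\int_{\Omega_r}|\nabla U|^2=\frac M{2r}+\mathsf U+o(1),\qquad\frac1{4\pi}\int\nabla U\cdot\nabla\psi=\sum_j\psi(\mathsf x_j)=2\mathsf U+M\psi_0(0).$$

For small $r$,

$$\frac1{8\pi}\int_{\Omega_r}|\nabla V|^2=\frac M{8\pi}\int_{|x|>r}|\nabla\Phi|^2-\sum_j\xi_j,\qquad\xi_j:=\frac1{8\pi}\int_{\mathbb R^3\setminus\Gamma_j}|\nabla\Phi(x-\mathsf x_j)|^2dx.$$

Add these identities and subtract $M$ times the same identities for a single nucleus. The result is

$$
\frac1{8\pi}\|\nabla\psi\|^2=\frac M{8\pi}\|\nabla\psi_0\|^2+\mathsf U-\sum_j\xi_j=Mh^2d_{\rm TF}+\mathsf U-\sum_j\xi_j. \tag{4.5}
$$

If $M\ge2$, the complement of $\Gamma_j$ contains the ball of radius $a_j$ centred at the nearest other nucleus. Since $r\Phi(r)$ decreases, $|\Phi'(r)|\ge\Phi(r)/r$. Therefore

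$$h^{-3}\xi_j\ge ch^{-3}a_j\Phi(3a_j)^2\ge c_0X_j.$$

If $M=1$, both $\xi_1$ and $X_1$ vanish. Now (4.1), (4.4) and (4.5) give (4.3). ∎

### 4.2 Decoupling of singularities

In the next proposition some nuclei may already have been cut out. This option is used only in Theorem 4.5.

**Proposition 4.2.** *Fix $\kappa'<\kappa_c$, $\varepsilon\in(0,\frac16]$ and $\theta>0$. There are $C_1=C_1(\kappa',\varepsilon)$ and $h_0=h_0(\varepsilon,\theta)$ with the following property. Let $h\le h_0$ and $J\subset\{1,\dots,M\}$. Put $b_j=0$ for $j\in J$. For $j\notin J$, let $b_j\ge\theta h^{-2}$ and assume that $\rho_\gamma=0$ in $B(\mathsf x_j,b_j)$. Then*

$$
\begin{aligned}
\int V\rho_\gamma\le{}&(1-\varepsilon)T_A(\gamma)+(1+C\varepsilon)\sum_{j}\mathsf{Weyl}(b_j)\\
&+\sum_{j\in J}\Bigl(\frac{F_j}{\kappa'}+C_1(1+a_j^{-1})\Bigr)+\varepsilon\|\partial A\|^2+\varepsilon h^3\operatorname{Tr}\gamma.
\end{aligned} \tag{4.6}
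$$

*Proof.* Write $\rho=\rho_\gamma$, $r_j=\min(a_j,1)$ and $R=\min(\theta,\varepsilon^5)h^{-2}$. For small $h$ we have $R\ge1$.

(i) *Cores.* For $j\in J$ take $\zeta_j\in C_0^\infty(B(\mathsf x_j,r_j))$, equal to $1$ on $B(\mathsf x_j,r_j/2)$, with $0\le\zeta_j\le1$ and $|\nabla\zeta_j|\le C/r_j$. Apply Theorem 3.1 to $\zeta_j\gamma\zeta_j$ with $t=\varepsilon/2$, and use

$$\|\mathcal D_A\zeta_ju\|^2\le2\|\zeta_j\mathcal D_Au\|^2+2\||\nabla\zeta_j|u\|^2.$$

Since the balls are disjoint and $r_j\le1$, summation gives

$$
\sum_{j\in J}\int\zeta_j^2V\rho\le\varepsilon T_A(\gamma)+\sum_{j\in J}\Bigl(\frac{F_j}{\kappa'}+\frac{C(\kappa',\varepsilon/2)}{r_j}+\frac C{r_j}\int_{B(\mathsf x_j,r_j)}\rho\Bigr). \tag{4.7}
$$

The factor $r$ in front of the kinetic energy in (3.1) is essential here. It makes the localization error of order $r_j^{-1}$ rather than $r_j^{-2}$, so that nuclear repulsion can pay for it however close the nuclei are.

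(ii) *Intermediate zone.* Put $R_j=\max(R,b_j)$ and $\Omega=\mathbb R^3\setminus\bigcup_jB(\mathsf x_j,R_j)$. Outside $\Omega$, the density vanishes except in the sets $\Gamma_j\cap B(\mathsf x_j,R)$ with $j\in J$. Hence the remaining part of $\int_{\mathbb R^3\setminus\Omega}V\rho$, together with the last term of (4.7), is at most $\int W_1\rho$, where

$$W_1=C\sum_{j\in J}\frac{1_{\Gamma_j\cap B(\mathsf x_j,R)}}{\max(r_j,|x-\mathsf x_j|)}.$$

The summands have disjoint supports. Therefore

$$\int W_1^4\le C\sum_{j\in J}r_j^{-1},\qquad \int W_1^{5/2}\le CR^{1/2}|J|\le C\varepsilon^{5/2}h^{-1}|J|.$$

By (2.3) and (3.6),

$$
\int W_1\rho\le\varepsilon T_A(\gamma)+C\varepsilon|J|\,\mathsf{Weyl}(0)+\frac\varepsilon2\|\partial A\|^2+C\varepsilon^{-3}\sum_{j\in J}r_j^{-1}. \tag{4.8}
$$

(iii) *Regular zone.* Let $W_2=V1_\Omega\le R^{-1}$ and $s=h^{-7/4}$. Then $s/R\to0$ as $h\to0$.

For $y\in\Gamma_j$ we have $W_2^+(y)=0$ if $|y-\mathsf x_j|<R_j-s$. Otherwise $W_2^+(y)\le\Phi(|y-\mathsf x_j|-s)$, because the distance to the nearest nucleus is $1$-Lipschitz. By (3.6),

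$$c_{\rm W}\int(W_2^+)^{5/2}\le(1+Cs/R)\sum_j\mathsf{Weyl}(R_j)\le(1+Cs/R)\sum_j\mathsf{Weyl}(b_j).$$

Apply (2.6) to $(1-3\varepsilon)^{-1}W_2$. For small $h$ we have $C_\varepsilon R^{-1/2}\le\varepsilon/2$ and $C_\varepsilon s^{-2}\le\varepsilon h^3$, so

$$
\int W_2\rho\le(1-3\varepsilon)T_A(\gamma)+(1+C\varepsilon)\sum_j\mathsf{Weyl}(b_j)+\frac\varepsilon2\|\partial A\|^2+\varepsilon h^3\operatorname{Tr}\gamma. \tag{4.9}
$$

Add (4.7)–(4.9) and use $r_j^{-1}\le1+a_j^{-1}$. ∎

### 4.3 Main results

**Theorem 4.3.** *Let $\bar\kappa<\kappa_c$ and $\delta>0$. There is $Z_0$ such that, if $Z\ge Z_0$ and $8\pi Z\alpha^2\le\bar\kappa$, then for all $N$ and $M$*

$$
\mathsf E(N,M,Z,\alpha)\ge(e_{\rm TF}-\delta)Z^{7/3}M-\delta ZN. \tag{4.10}
$$

*Proof.* Choose $\kappa'\in(\bar\kappa,\kappa_c)$, and then $\varepsilon$ so small that $\kappa'^{-1}+2\varepsilon\le\bar\kappa^{-1}$. Insert (4.6), with $J=\{1,\dots,M\}$, in (4.3). For small $h$ the remaining kinetic and field terms are non-negative. By (3.5),

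$$\mathsf{Weyl}(0)+h^{-1}d_{\rm TF}=-h^{-1}e_{\rm TF}.$$

Hence

$$Z^{-2}\langle\Psi,\mathsf H\Psi\rangle\ge(e_{\rm TF}-C\varepsilon)h^{-1}M+\sum_j\bigl(c_0X_j-C_1(1+a_j^{-1})\bigr)-2\varepsilon h^3N.$$

If $a_j\le1$, then $X_j=h^{-3}a_j^{-1}$, and the $j$-th summand is non-negative as soon as $c_0h^{-3}\ge2C_1$. If $a_j>1$, the summand is at least $-2C_1$, which exceeds $-\varepsilon h^{-1}$ for small $h$. None of the conditions on $h$ involves $N$, $M$ or the positions. Taking $\varepsilon$ small compared with $\delta$ proves (4.10). ∎

**Corollary 4.4.** (i) *For every $\bar\kappa<\kappa_c$ there is $\alpha_0>0$ such that matter is stable whenever $\alpha\le\alpha_0$ and $8\pi Z\alpha^2\le\bar\kappa$. The constant $\kappa_c$ is optimal, and (1.4) holds.*

(ii) *Let $Z\to\infty$ through the integers, with $8\pi Z\alpha^2\le\bar\kappa<\kappa_c$. Then, uniformly in $M$,*

$$M^{-1}\mathsf E(MZ,M,Z,\alpha)=e_{\rm TF}Z^{7/3}+o(Z^{7/3}).$$

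*Proof.* (i) The energy is non-increasing in $Z$ by definition. Apply Theorem 4.3 with $Z=\bar\kappa/(8\pi\alpha^2)$, which exceeds $Z_0$ for small $\alpha$. This gives stability, and so $\liminf8\pi\alpha^2Z_{\rm mat}\ge\kappa_c$. Proposition 3.2 gives $\limsup8\pi\alpha^2Z_{\rm at}\le\kappa_c$. Since $Z_{\rm mat}\le Z_{\rm at}$, (1.4) follows.

(ii) The lower bound is (4.10). For the upper bound, take a nearly optimal state and potential for one atom, both compactly supported. Place $M$ copies far apart and antisymmetrize. The interaction between the copies tends to zero, so

$$
\mathsf E(MZ,M,Z,\alpha)\le M\,\mathsf E(Z,1,Z,\alpha). \tag{4.11}
$$

With $A=0$ the energy of the neutral atom is $e_{\rm TF}Z^{7/3}+o(Z^{7/3})$ by [LS]. ∎

**Theorem 4.5.** *Fix $\kappa\in(0,\kappa_0)$, and let $Z\to\infty$ through the integers with $8\pi Z\alpha^2=\kappa$. Then, uniformly in $M$,*

$$
M^{-1}\mathsf E(MZ,M,Z,\alpha)=e_{\rm TF}Z^{7/3}+2S(\kappa)Z^2+o(Z^2). \tag{4.12}
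$$

*Proof.* The estimate from above follows from (4.11) and (3.8).

For the estimate from below we choose parameters in the following order: $\kappa'\in(\kappa,\kappa_0)$, a large integer $n$, a small $\varepsilon$, and finally a small $h$. Let $J=\{j:a_j<h^{-2}\}$.

(i) *Cutting the field.* For $j\notin J$ put $\bar a_j=\min(a_j,h^{-3})$. As in the proof of Theorem 5.2 of [I], we select a dyadic shell with little field energy. There is $\beta_j\in\{2^{-1}\bar a_j,\dots,2^{-n}\bar a_j\}$ such that

$$\int_{\beta_j<|x-\mathsf x_j|<2\beta_j}|\partial A|^2dx\le F_j/n .$$

Subtract from $A$ its mean over this shell. Multiply the result by a cut-off equal to $1$ on $B(\mathsf x_j,\beta_j)$ and supported in $B(\mathsf x_j,2\beta_j)$, and call it $A_j$. On $B(\mathsf x_j,\beta_j)$ this potential is gauge equivalent to $A$. The Poincaré inequality in the shell gives

$$
\|\partial A_j\|^2\le(1+C/n)F_j. \tag{4.13}
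$$

(ii) *Cutting the state.* Put $b_j=(1-\varepsilon)\beta_j$ for $j\notin J$. Choose a partition of unity $\chi_0^2+\sum_{j\notin J}\chi_j^2=1$, with $\chi_j$ supported in $B(\mathsf x_j,\beta_j)$ and equal to $1$ on $B(\mathsf x_j,b_j)$. These balls are disjoint and $\beta_j\ge2^{-n}h^{-2}$. We can therefore make the error in (2.1) at most $C_{n,\varepsilon}h^4N\le\varepsilon h^3N$.

Apply Proposition 4.2 to $\chi_0\gamma\chi_0$. Apply Proposition 3.3, with $q=c_1$ and the potential $A_j$, to the gauge transform of each $\chi_j\gamma\chi_j$. In both cases take $\theta=2^{-n-1}$. Adding the results and using (4.13) and (3.6), we obtain

$$
\begin{aligned}
\int V\rho_\gamma\le{}&(1-c_1h^2)T_A(\gamma)+\bigl((\kappa'^{-1}+\varepsilon)(1+C/n)+\varepsilon\bigr)\|\partial A\|^2\\
&+M\bigl(\mathsf{Weyl}(0)-2S(\kappa')\bigr)+\sum_j\mathcal R_j+2\varepsilon h^3N,
\end{aligned} \tag{4.14}
$$

where

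$$\mathcal R_j=\begin{cases}C\varepsilon h^{-1}+C_1(1+a_j^{-1})+2|S(\kappa')|,&j\in J,\\ \varepsilon+C\varepsilon Y(\beta_j),&j\notin J.\end{cases}$$

For large $n$ and small $\varepsilon$ and $h$, the coefficient of $\|\partial A\|^2$ in (4.14) is at most $\kappa^{-1}-c_1h^3$.

(iii) *Absorbing the errors.* For $j\in J$ we have $X_j=h^{-3}a_j^{-1}\ge h^{-1}$. Hence $\mathcal R_j\le c_0X_j$ for small $\varepsilon$ and $h$.

For $j\notin J$ we have

$$Y(\beta_j)\le2^{7n}Y(\bar a_j)\le2^{7n}(X_j+h^6).$$

If $C\varepsilon2^{7n}\le c_0$ and $h$ is small, then $\mathcal R_j\le c_0X_j+2\varepsilon$.

Insert (4.14) in (4.3) and use $h^3N=M$. This gives

$$Z^{-2}\langle\Psi,\mathsf H\Psi\rangle\ge M\bigl(h^{-1}e_{\rm TF}+2S(\kappa')-5\varepsilon\bigr)$$

for all $h$ below a bound which does not depend on $M$ or the positions. Here $\varepsilon$ can be arbitrarily small and $\kappa'$ arbitrarily close to $\kappa$. Continuity of $S$ completes the proof. ∎

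### 4.4 Problems and remarks

**Remark 4.6.** (i) By Proposition 2.2, the limit of $\alpha^2Z_{\rm mat}(\alpha)$ lies between $3\sqrt3/16>0.32$ and $9\pi^2/8<11.2$.

(ii) Theorem 3.1 is proved by compactness. Consequently $\alpha_0$ is not explicit and may tend to zero as $\bar\kappa\to\kappa_c$. We make no claim at $\kappa=\kappa_c$, and no new claim at $\alpha=1/137$. In this respect (1.4) is weaker than its relativistic counterpart in [LiY].

(iii) The restriction $\kappa<\kappa_0$ in Theorem 4.5 enters only through the one-atom results (3.7) and (3.8).

**Problem 4.7.** Is $Z_{\rm mat}(\alpha)=Z_{\rm at}(\alpha)$ exactly, for all sufficiently small $\alpha$?

**Problem 4.8.** Does the constant in (1.3) change if only one zero mode is allowed? If it does not, the limit in (1.4) is the one-electron critical coupling of [FLL].
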